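\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\Ad}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\title[Rational points on the quintic del Pezzo threefold]{Rational points of bounded height on the quintic del Pezzo threefold}
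\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Manin's conjecture, Fano threefold, Grassmannian, thin set}
\subjclass[2020]{11G35, 11G50, 14G05, 14J45.}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for all quintic del Pezzo threefolds over number fields. The exceptional set is the Zariski dense set of points on rational lines, and we count these points as well. We also treat the varieties of reductions of dimension $6$, $12$ and $24$.
\end{abstract}
\maketitle

\section{Introduction}

Manin's conjecture \cite{FMT} predicts the number of rational points of bounded height on a Fano variety. It is known for flag varieties \cite{FMT}, toric varieties \cite{BT}, equivariant compactifications of vector groups \cite{CLT} and many spherical threefolds \cite{BBDG}. Recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} extended it to compactifications of solvable groups, of semisimple groups and of a class of spherical homogeneous spaces. In this paper we prove it for a Fano threefold of Picard rank one which lies in none of these classes.

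Let $X$ be a smooth, geometrically rational Fano variety over a number field $K$, with $X(K)\neq\emptyset$ and $\mathrm{Pic}(X_{\bar K})\cong\ZZ$. Let $c$ be its index. An adelic metric on $\omega_X^{-1}$ gives a height $\cH$ on $X(K)$ and a Tamagawa measure $\tau$ on $X(\Ad)$. In the form due to Peyre \cite{Pey95,Pey03}, the conjecture asks for a thin set $\Theta\subset X(K)$ such that
\begin{equation}\label{manin}
\#\{x\in X(K)\setminus\Theta \mid \cH(x)\le B\}\sim \frac1c\,\tau(X(\Ad))\,B\qquad (B\to\infty).
\end{equation}
Threefolds of index $4$ or $3$ are homogeneous, so \cite{FMT} applies to them. As far as we know, the conjecture has not been proved for any other Fano threefold of geometric Picard rank one.

The threefolds of index $2$ have degree at most $5$. Those of degree $5$, the \emph{quintic del Pezzo threefolds} $V_5$, are the forms of a smooth codimension three linear section of $Gr(2,5)\subset\PP^9$. The sections of dimension $4$ and $5$ are compactifications of vector groups \cite{DKM}. The sections of dimension $2$ were treated in the split case by de la Bret\`eche \cite{Bre} and Bernert--Derenthal \cite{BD}, and in the presence of a conic bundle by Heath-Brown--Loughran \cite{HBL}. The threefold is a compactification of $PGL_2/S_4$, whose finite stabilizer puts it outside the scope of \cite{TTT}. Moreover it is covered by lines, and each rational line has $\gg B$ points of height at most $B$. We prove

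\begin{theo}\label{intro1} \emph{(Theorem \ref{V5})}
Let $X$ be a quintic del Pezzo threefold over a number field $K$, with any adelic metric on $\omega_X^{-1}$. Let $\Theta_0\subset X(K)$ be the set of points lying on a line defined over $K$.
\begin{enumerate}
\item The set $\Theta_0$ is thin. For every thin set $\Theta\supset\Theta_0$, the formula \eqref{manin} holds with $c=2$, and the points of $X(K)\setminus\Theta$ are equidistributed with respect to $\tau$.
\item For every nonempty Zariski open subset $U\subset X$,
\[
\#\{x\in U(K)\mid \cH(x)\le B\}\sim \frac12\Big(\tau(X(\Ad))+\sum_{\ell}\tau_\ell(\ell(\Ad))\Big)B .
\]
Here $\ell$ runs over the lines defined over $K$ which meet $U$, and $\tau_\ell$ is the Tamagawa measure of $\ell$ for the induced metric. The series converges and its sum is positive.
\end{enumerate}
\end{theo}

Thus no Zariski closed exceptional set gives Peyre's constant. Dense families of lines were identified as an obstruction of this kind by Browning--Loughran \cite{BL17} and Peyre \cite{Pey21}; see also Gao \cite{Gao}. A comparable asymptotic formula with a dense exceptional set, in Picard rank two, is due to Browning--Heath-Brown \cite{BHB}. The exceptional set proposed by Lehmann--Sengupta--Tanimoto \cite{LST} is thin and contains $\Theta_0$, so Theorem \ref{intro1} confirms their prediction for $V_5$.

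The threefold $V_5$ is the first of four Fano varieties of Picard rank one which Iliev and Manivel \cite{IM} attach to the Severi varieties. The others have dimension $6$, $12$, $24$ and index $3$, $5$, $9$. Our argument is the same for all four.

\begin{theo}\label{intro2} \emph{(Theorem \ref{main})}
The formula \eqref{manin} and equidistribution hold for all varieties of reductions over number fields.
\end{theo}

We explain the proof for $V_5$ over $\QQ$. The task is to count primitive lattices $L\subset\ZZ^5$ of rank two and covolume at most $T=B^{1/2}$ on which three alternating forms vanish. As in Schmidt's count of all sublattices \cite{Sch68}, we pass to a short vector $x\in L$, typically of size $P=T^{1/2}$. Unless $x$ lies on a certain projected Veronese surface $Z\subset\PP^4$, it determines $L$. The covolume is then $\|f(x)\|/d$, where $f$ is a vector of cubic forms defining $Z$ and $d$ is the greatest common divisor of its entries. So we have to count vectors of size $P$ which lie on $Z$ modulo some $d\asymp P$. A modulus as large as the vectors is only just beyond the trivial range, and a small saving in an exponential sum is enough. A lattice may have several short vectors, so we weight them in such a way that the total weight in every lattice is exactly $1$. The short vectors on $Z$ account for the lines.

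In \S\ref{sgeo} we describe the geometry. In \S\ref{sweight} we construct the weight from the functional equation of an Eisenstein series. In \S\ref{supper} we prove upper bounds of the correct order, and in \S\ref{sblow} we count points on the blow-up of $Z$ with respect to two heights. Theorem \ref{intro2} is deduced in \S\ref{smain} and Theorem \ref{intro1} in \S\ref{sV5}.

\subsection{Notations}
Let $\Ad$ be the ring of adeles of $K$ and $\Delta=|\mathrm{disc}\,K|^{1/2}$. At a finite place $v$, or prime $\fp$, the size of the residue field is $q_v$, or simply $q$. The Haar measure on $K_v$ gives volume $1$ to the ring of integers if $v$ is finite. It is Lebesgue measure on $\RR$ and twice Lebesgue measure on $\CC$. Its modulus is $|\cdot|_v$.

On $K_v^N$ we put $\|x\|_v=\max|x_i|_v$, $(\sum x_i^2)^{1/2}$ or $\sum x_i\bar x_i$, according as $v$ is finite, real or complex. The height of a nonzero vector or of a point of $\PP^{N-1}(K)$ is $H(x)=\prod_v\|x\|_v\ge 1$. The height $H(M)$ of a subspace $M$ is that of its Pl\"ucker vector.

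For a finite set $\Sigma$ of places containing the archimedean ones, let $K_\Sigma=\prod_{v\in\Sigma}K_v$, and let $|\cdot|_\Sigma$ and $\|\cdot\|_\Sigma$ be the products over $v\in\Sigma$. Let $R$ be the ring of $\Sigma$-integers, $\Nm$ the norm on its ideals, and $\rho_\Sigma$ the residue at $s=1$ of $\prod_{v\notin\Sigma}(1-q_v^{-s})^{-1}$. For a Fano variety $Y$ whose geometric Picard group is $\ZZ^r$ with trivial Galois action, the Tamagawa measure of \cite{Pey95} is
\begin{equation}\label{tam}
\tau_Y=\rho_\Sigma^{\,r}\,\Delta^{-\dim Y}\prod_{v\in\Sigma}\tau_{Y,v}\prod_{v\notin\Sigma}(1-q_v^{-1})^r\tau_{Y,v},
\end{equation}
where $\tau_{Y,v}$ is the measure on $Y(K_v)$ defined by the metric on $\omega_Y^{-1}$. It does not depend on $\Sigma$.

A function on a manifold over $K_\Sigma$ is \emph{smooth} if it is $C^\infty$ in the archimedean variables and locally constant in the others. Implied constants may depend on $K$, $X$, $\Sigma$, $\eps$ and the test functions.

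\section{Varieties of reductions}\label{sgeo}

In this section we recall the varieties of Iliev and Manivel and set up heights and measures on them.

\subsection{Trisecant lines}
Let $c\in\{2,3,5,9\}$ and $n=3c-1$. Consider the complex Jordan algebra of Hermitian $3\times3$ matrices over the composition algebra of dimension $c-1$, and let $J_0\cong\CC^n$ be its traceless part. The matrices of rank one form a Severi variety, which is $v_2(\PP^2)$, $\PP^2\times\PP^2$, $Gr(2,6)$ or the Cayley plane. Projection from the identity matrix embeds it in $\PP(J_0)$ as a nondegenerate subvariety of codimension $c$. Let $Y\subset Gr(2,J_0)$ be the closure of the set of lines meeting this subvariety in three distinct points.

\begin{theo}\label{IMthm} \cite{IM}
The variety $Y$ is a smooth rational Fano variety of dimension $3(c-1)$. Its Picard group is generated by the Pl\"ucker bundle $\cO(1)$, and $\omega_Y^{-1}\cong\cO(c)$. The projection from the point-line incidence variety over $Y$ to $\PP(J_0)$ is the blow-up along the projected Severi variety.
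\end{theo}

\begin{defi}
Let $V=K^n$. A closed subvariety $X\subset Gr(2,V)$ is a \emph{variety of reductions over $K$} if some linear isomorphism $V\otimes_K\CC\cong J_0$ carries $X_\CC$ to $Y$.
\end{defi}

Fix such an $X$, and write $\PP=\PP(V)$ for the space of lines in $V$. Let $\cU$ be the tautological subbundle on $X$ and $W=\PP(\cU)=\{(x,L)\mid x\subset L\}$. We have projections
\[
X\xleftarrow{\ \pi\ }W\xrightarrow{\ \beta\ }\PP ,
\]
and $\beta$ is the blow-up along a form $Z\subset\PP$ of the projected Severi variety. Let $E$ be the exceptional divisor, and let $h$ and $g$ be the classes of $\beta^*\cO(1)$ and $\pi^*\cO(1)$. We identify $W\setminus E$ with $\PP\setminus Z$. For $x\notin Z$, let $L_x\in X$ be the unique plane containing $x$. For $z\in Z$, put $\Lambda_z=\pi(\beta^{-1}(z))$. Finally let
\[
\Theta_0=\pi(E(K))=\bigcup_{z\in Z(K)}\Lambda_z(K).
\]

\begin{lemm}\label{geom}
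\begin{enumerate}
\item We have $g=3h-E$ and $-K_W=2h+(c-1)g$. The set $\Theta_0$ is thin.
\item There is a cubic map $f:V\to\wedge^2V$ over $K$ whose coordinates generate the ideal sheaf of $Z$, such that $f(x)$ spans $\wedge^2L_x$ for $x\notin Z$. For $z\in Z$, the image $M_z$ of $df_z$ has dimension $c$, and $\Lambda_z=\PP(M_z)$.
\item For $z\in Z(K)$, the space $M_z$ is spanned by vectors of height $O(H(z)^2)$. Moreover $\sum_{z\in Z(K)}H(M_z)^{-1}<\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The two projections give $-K_W=nh-(c-1)E$ and $-K_W=(2h-g)+cg$. Since $n-2=3(c-1)$, we get $g=3h-E$. Hence $E$ has degree $3$ on the fibers of $\pi$. As $E$ is geometrically integral, $\pi(E(K))$ is thin.

(2) The Pl\"ucker coordinates pull back to sections of $3h-E$ without common zero. These are cubic forms vanishing on $Z$, and we let $f$ be the vector they form. On $\beta^{-1}(z)$, the projectivized normal space at $z$, the sections restrict to the linear forms given by $df_z$. So $df_z$ is injective on the normal space and $\Lambda_z=\PP(M_z)$. By Nakayama's lemma the cubics generate the ideal sheaf.

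(3) The partial derivatives of $f$ are quadratic and their values span $M_z$, which gives the first claim. The spaces $M_z$ form a subbundle of $\wedge^2V\otimes\cO_Z$ isomorphic to $N_{Z/\PP}(-3)$. The dual of its determinant is $\omega_Z^{-1}(3c-n)=\omega_Z^{-1}(1)$. If $Z(K)\ne\emptyset$, then $Z$ is a flag variety $G/P$ over $K$, and its anticanonical height zeta function converges for $\mathrm{Re}\,s>1$ by \cite[\S2]{FMT}. Since $\cO(1)$ is ample, the series converges.
\end{proof}

\subsection{Tamagawa measures}
The norms $\|\cdot\|_v$ give metrics on $h$ and $g$, hence on the anticanonical bundles of $\PP$, $W$ and $X$. We call these metrics \emph{standard} and write $\tau_\PP$, $\tau_W$, $\tau_X$ for their measures. Put
\[
\delta_v(x)=\|f(x)\|_v/\|x\|_v^3 .
\]
This is the norm of the canonical section of $\cO(E)$. It is a continuous function on $W(K_v)$ which vanishes exactly on $E(K_v)$. The identification $\omega_W^{-1}=\beta^*\omega_\PP^{-1}(-(c-1)E)$ gives
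\begin{equation}\label{tauW}
\tau_{W,v}=\delta_v^{\,1-c}\,\tau_{\PP,v}.
\end{equation}
Let $\sigma=\tau_{\PP^1}(\PP^1(\Ad))$ be the standard Tamagawa number of $\PP^1$.

\begin{lemm}\label{push}
We have $\pi_*\tau_W=\sigma\,\tau_X$.
\end{lemm}

\begin{proof}
Scale the isomorphism $\omega_X^{-1}\cong\cO(c)$ so that the two identifications of $\omega_W^{-1}$ in the proof of Lemma \ref{geom} agree. By the product formula this does not change $\tau_X$. Then $\omega_W^{-1}=\omega_{W/X}^{-1}\otimes\pi^*\omega_X^{-1}$ is an isometry, where $\omega_{W/X}^{-1}=\cO(2h-g)$. Every plane $L\in X(K_v)$ is isometric to $K_v^2$, so every fiber of $\pi$ has volume $\tau_{\PP^1,v}(\PP^1(K_v))$. Now apply \eqref{tam} to $W$, $X$ and $\PP^1$.
\end{proof}

\subsection{Integral models}
From now on $\Sigma$ is a finite set of places, containing the archimedean and the ramified ones, with the following properties.
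\begin{itemize}
\item $R$ is a principal ideal domain, and $f$ has coefficients in $R$.
\item The coordinates of $f$ define a subscheme $\cZ\subset\PP^{n-1}_R$ which is smooth over $R$.
\item The fibers of $\cZ$ are geometrically irreducible of codimension $c$ and lie in no hyperplane.
\end{itemize}
Every sufficiently large $\Sigma$ has these properties.

The ring $R$ is a lattice of covolume $\Delta$ in $K_\Sigma$. It is its own annihilator for the standard additive character $e$ of $K_\Sigma$. We use three more standard facts, which follow from the unit theorem and the class number formula.
\begin{itemize}
\item[(F1)] If $x\in K^n$ and $a\in K_\Sigma^\times$ satisfy $\|x\|_\Sigma\asymp|a|_\Sigma$, then there is $\epsilon\in R^\times$ with $\|\epsilon x\|_v\asymp|a|_v$ for all $v\in\Sigma$.
\item[(F2)] Any translate of a box $\{|y_v|_v\le s_v,\ v\in\Sigma\}\subset K_\Sigma$ contains $O(1+\prod_v s_v/\Nm\fa)$ elements of a fractional ideal $\fa$.
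\item[(F3)] The map $|\cdot|_\Sigma:K_\Sigma^\times/R^\times\to\RR_{>0}$ sends the measure $d\lambda/|\lambda|_\Sigma$ to $\Delta\rho_\Sigma\,dp/p$.
\end{itemize}

A point of $(\PP\setminus Z)(K)$ has a primitive representative $x\in R^n$, unique up to a unit. Let $\fd(x)$ be the ideal generated by the coordinates of $f(x)$. Writing $\delta_\Sigma=\prod_{v\in\Sigma}\delta_v$, we have
\begin{equation}\label{heights}
H(x)=\|x\|_\Sigma,\qquad H(L_x)=\frac{\|f(x)\|_\Sigma}{\Nm\fd(x)}=\frac{H(x)^3\,\delta_\Sigma(x)}{\Nm\fd(x)}.
\end{equation}

For a nonzero ideal $\fm\subset R$, let $C(\fm)\subset(R/\fm)^n$ be the set of primitive classes $b$ with $f(b)=0$. Its cardinality $\nu(\fm)$ is multiplicative. By Hensel's lemma and the Lang--Weil estimate,
\begin{equation}\label{nu}
\nu(\fp^j)=\gamma_\fp\,q^{j(n-c)}\quad(j\ge1),\qquad \gamma_\fp=1+O(q^{-1/2}).
\end{equation}
Expanding $\prod_{\fp\mid\fm}(1+(\gamma_\fp-1))$ and using $\sum_\fp|\gamma_\fp-1|/q<\infty$, we obtain
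\begin{equation}\label{nusum}
\nu(\fm)\ll\Nm\fm^{\,n-c+\eps},\qquad \sum_{\Nm\fm\le D}\nu(\fm)\ll D^{\,n-c+1}.
\end{equation}

\section{Rational points in subspaces}\label{sweight}

In this section we construct a weight on the rational points of a plane whose total is independent of the plane. We begin with some geometry of numbers.

\begin{lemm}\label{gon}
Let $M\subset K^N$ be a subspace of dimension $j\geq 1$. The following hold with constants depending only on $K$ and $N$.
\begin{enumerate}
\item $M$ contains a nonzero vector of height $O(H(M)^{1/j})$.
\item If $M$ is spanned by vectors of height at most $T$, then $\PP(M)$ has $O(T^j/H(M))$ rational points of height at most $T$.
\item If $j=2$, then $\PP(M)$ has $O(1+P^2/H(M))$ rational points of height at most $P$, for every $P>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $d=[K:\QQ]$. The integral vectors of $M$ form a lattice of rank $jd$ and covolume $\asymp H(M)$ in $M\otimes_\QQ\RR$ \cite[Theorem 1]{Sch67}. An integral vector of length $r$ has height $O(r^d)$. Conversely, a point of height at most $T$ has an integral representative of length $O(T^{1/d})$.

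Minkowski's theorem now gives (1). In (2), multiplying by an integral basis of $K$ yields $jd$ independent lattice vectors of length $O(T^{1/d})$. A ball of radius $O(T^{1/d})$ therefore contains $O(T^j/H(M))$ lattice points. In (3), either there is at most one such point or (2) applies.
\end{proof}

The next proof uses the contour shift that produces approximate functional equations (cf. \cite[\S5.2]{IK}).

\begin{prop}\label{weight}
There is a continuous function $\psi$ on $[0,\infty)$, depending only on $K$, such that
\begin{equation}\label{one}
\sum_{x\in\PP(L)(K)}\psi\Big(\frac{H(x)^2}{H(L)}\Big)=1
\end{equation}
for every two dimensional subspace $L\subset V$. It satisfies $\psi(y)\ll_A(1+y)^{-A}$ for all $A$, and
\[
\psi(0)=1,\qquad \int_0^\infty\psi(p^2)\,p\,dp=\frac1\sigma .
\]
\end{prop}

\begin{proof}
In a basis of $L$, the norms on $L$ have the form $x\mapsto\|xm_v\|_v$ for some $m\in GL_2(\Ad)$ with $|\det m|=H(L)$. Hence
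\[
\cE_L(s)=\sum_{x\in\PP(L)(K)}\big(H(L)/H(x)^2\big)^{s}\qquad(\mathrm{Re}\,s>1)
\]
is the value at $m$ of the spherical Eisenstein series of $GL_2$. Let $\xi(s)=\xi(1-s)$ be the completed Dedekind zeta function of $K$. We recall the following facts (\cite[\S1]{JZ}, \cite[\S2]{FMT}).
\begin{itemize}
\item The product $\xi(2s)\cE_L(s)$ extends meromorphically to $\CC$ and is invariant under $s\mapsto1-s$.
\item Its only poles are simple ones at $0$ and $1$. Away from them it is bounded in vertical strips.
\item The residue of $\cE_L$ at $1$ is independent of $m$.
\end{itemize}
This residue equals $\sigma/2$, because $\#\{x\in\PP^1(K)\mid H(x)^2\le B\}\sim\sigma B/2$ by Schanuel's theorem (see \cite[\S6]{Pey95}).

Put $\tilde\psi(s)=C_0(2s-1)\xi(2s)e^{s(s-1)}$, where $C_0$ is chosen so that $\tilde\psi(1)=2/\sigma$. Define
\[
\psi(y)=\frac1{2\pi i}\int_{\mathrm{Re}\,s=2}\tilde\psi(s)y^{-s}\,ds\qquad(y>0).
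\]
The only pole of $\tilde\psi$ is a simple pole at $0$, and $\tilde\psi$ decays rapidly in vertical strips. Moving the line of integration shows that $\psi$ decays rapidly at infinity and extends continuously to $0$. Mellin inversion gives $\int_0^\infty\psi(p^2)p\,dp=\tilde\psi(1)/2=1/\sigma$.

The left side of \eqref{one} is $I=\frac1{2\pi i}\int_{\mathrm{Re}\,s=2}\tilde\psi(s)\cE_L(s)\,ds$. The integrand changes sign under $s\mapsto1-s$. So the integral over $\mathrm{Re}\,s=-1$ is $-I$, and the residues at $0$ and $1$ are equal. The residue at $1$ is $\tilde\psi(1)\sigma/2=1$. Therefore $2I=2$.

Finally take $L=\langle e_1,e_2+je_3\rangle$ in the standard basis, and let $j\to\infty$, so that $H(L)\to\infty$. Every point $x\ne e_1$ of $\PP(L)$ has $H(x)\ge H(L)$ by Hadamard's inequality. By Lemma \ref{gon} (3), these points contribute $O(1/H(L))$ to \eqref{one}. The remaining term is $\psi(1/H(L))$, so $\psi(0)=1$.
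\end{proof}

\section{Upper bounds}\label{supper}

In this section we bound the number of rational points on $X$ and on $W\setminus E$, with no loss in the order of magnitude. For $P,T>0$ let
\[
A(P,T)=\{x\in(\PP\setminus Z)(K)\mid H(x)\le P,\ H(L_x)\le T\}.
\]
For $\lambda\ge1$, a point $x\in\PP(L)(K)$ is called \emph{$\lambda$-short} if $H(x)^2\le\lambda H(L)$.

\begin{lemm}\label{short}
The number of $x\in A(P,T)$ which are $\lambda$-short in $L_x$ is $O_\lambda(P^2T^{c-1})$. For $v_0\in\Sigma$ and $\eta_0>0$, the number of these with $\delta_{v_0}(x)\le\eta_0$ is $O_\lambda(\eta_0P^2T^{c-1})$.
\end{lemm}

\begin{proof}
Fix powers of two $P_1$, $T_1$ and $\eta_v\ll1$ for $v\in\Sigma$. Consider the $\lambda$-short points with
\[
H(x)\asymp P_1,\qquad H(L_x)\asymp T_1,\qquad \delta_v(x)\asymp\eta_v\quad(v\in\Sigma).
\]
Put $\eta=\prod_v\eta_v$ and $D=P_1^3\eta/T_1$. By \eqref{heights} we have $\Nm\fd(x)\asymp D$, and shortness gives $D\ll_\lambda P_1\eta$.

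Choose $a\in K_\Sigma^\times$ with $|a|_\Sigma=P_1$. By (F1), each of our points has a primitive representative $x$ such that $y=a^{-1}x$ satisfies
\[
\|y\|_v\asymp1,\qquad \|f(y)\|_v\ll\eta_v\qquad(v\in\Sigma).
\]
Near a nonzero point of the cone over $Z$, some $c$ coordinates of $f$ are part of an analytic coordinate system, by Lemma \ref{geom} (2). By compactness, the possible $y_v$ are covered by $O(\eta_v^{c-n})$ balls of the form $\|y_v-y_v'\|_v\le\eta_v$.

Fix one ball at each place of $\Sigma$, the ideal $\fd=\fd(x)$, and the class of $x$ in $C(\fd)$. By (F2) there remain $O((1+P_1\eta/D)^n)=O_\lambda((P_1\eta/D)^n)$ choices for $x$. By \eqref{nusum}, the number of points is
\[
\ll_\lambda \eta^{c-n}D^{n-c+1}(P_1\eta/D)^n=\eta^cP_1^nD^{1-c}=\eta\,P_1^2\,T_1^{c-1},
\]
where we used $n=3c-1$. Summing over $P_1\ll P$, $T_1\ll T$ and the $\eta_v$ proves both claims.
\end{proof}

\begin{prop}\label{upper}
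For all $P,T>0$ we have
\[
\#\{L\in X(K)\mid H(L)\le T\}\ll T^c,\qquad \#A(P,T)\ll P^2T^{c-1}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{gon} (1), every $L$ contains a $\lambda_0$-short point, for a fixed $\lambda_0$. If this point is outside $Z$, it determines $L$. By Lemma \ref{short} with $P=(\lambda_0T)^{1/2}$, there are $O(T^c)$ such $L$ of height at most $T$.

Otherwise the point is some $z\in Z(K)$ with $H(z)^2\ll T$, and $L\in\PP(M_z)$. By Lemma \ref{geom} (3) and Lemma \ref{gon} (2), there are $O(T^c/H(M_z))$ choices for $L$. The sum over $z$ converges, and the first bound follows.

The $1$-short points of $A(P,T)$ are bounded by Lemma \ref{short}. For the others we have $H(L_x)\le P^2$. By Lemma \ref{gon} (3) and the first bound, their number is
\[
\ll\sum_{L\in X(K),\ H(L)\le T}\frac{P^2}{H(L)}\ll P^2T^{c-1},
\]
since $c\ge2$.
\end{proof}

\section{Rational points on the blow-up}\label{sblow}

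This section is devoted to the following result. It is an instance of the count with all heights proposed by Peyre \cite[Question 4.8]{Pey21}.

\begin{theo}\label{blow}
Let $F$ be a continuous function of compact support on $W(\Ad)\times\RR_{>0}^2$. Then
\[
\lim_{T\to\infty}\frac1{T^c}\sum_{x\in(W\setminus E)(K)}F\Big(x,\frac{H(x)}{T^{1/2}},\frac{H(L_x)}{T}\Big)=\int F(x,p,t)\,p^2t^{c-1}\,d\tau_W(x)\frac{dp}p\frac{dt}t .
\]
\end{theo}

We first estimate an exponential sum and the mean of a local density.

\subsection{Congruence conditions}
For a nonzero ideal $\fm=(m)$ of $R$ and $u\in R^n$, put
\[
G(m,u)=\sum_{b\in C(\fm)}e(u\cdot b/m).
\]
Let $\fm_1$ be the product of the primes which divide $\fm$ exactly once.

\begin{lemm}\label{expsum}
If $u\neq0$, then $G(m,u)\ll\Nm\fm^{\,n-c+\eps}\,\|u\|_\Sigma/\Nm\fm_1$.
\end{lemm}

\begin{proof}
The sum factors over the prime powers dividing $\fm$. Suppose that $\fp\mid\fm_1$ and $u\not\equiv0\bmod\fp$. Summing along the lines through the origin, we find that the factor at $\fp$ is
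\[
q\cdot\#\{z\in\cZ(\FF_q)\mid u\cdot z=0\}-\#\cZ(\FF_q).
\]
The fiber of $\cZ$ is irreducible and nondegenerate of dimension $n-c-1$, and its degree is independent of $\fp$. So this factor is $O(q^{n-c-1})$. At all other primes we use the trivial bound \eqref{nu}.

The implied constants multiply to $O(\Nm\fm^\eps)$. The product of the primes dividing all coordinates of $u$ has norm at most $\|u\|_\Sigma$, because $H(u)\ge1$. The lemma follows.
\end{proof}

For $\fp\notin\Sigma$ and $j\ge0$, let $w_\fp(j)$ be the volume of $\{y\in K_\fp^n\mid \|y\|_\fp=1,\ \|f(y)\|_\fp=q^{-j}\}$. By \eqref{nu},
\begin{equation}\label{wp}
w_\fp(0)=1-q^{-n}-\gamma_\fp q^{-c},\qquad w_\fp(j)=\gamma_\fp(1-q^{-c})q^{-jc}\quad(j\ge1).
\end{equation}
For a nonzero ideal $\fd\subset R$, put $w(\fd)=\prod_{\fp\notin\Sigma}w_\fp(\mathrm{ord}_\fp\fd)$.

\begin{lemm}\label{mean}
We have $\sum_{\Nm\fd\le D}w(\fd)\Nm\fd^c=(\rho_\Sigma\fS+o(1))D$ as $D\to\infty$, where
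\[
\fS=\prod_{\fp\notin\Sigma}(1-q^{-1})^2\,\tau_{W,\fp}(W(K_\fp)).
\]
\end{lemm}

\begin{proof}
Write $w(\fd)\Nm\fd^c=\sum_{\fa\mid\fd}w'(\fa)$. By \eqref{wp}, the local factors of $w'$ at exponents $0$, $1$ and $j\ge2$ are $1+O(q^{-2})$, $O(q^{-1/2})$ and $0$. So $\sum_\fa|w'(\fa)|/\Nm\fa$ converges. The ring $R$ has $(\rho_\Sigma+o(1))D$ ideals of norm at most $D$. Hence the formula holds with
\[
\fS=\sum_\fa\frac{w'(\fa)}{\Nm\fa}=\prod_\fp(1-q^{-1})\sum_{j\ge0}w_\fp(j)q^{j(c-1)}.
\]
The inner sum is $\int_{\|y\|_\fp=1}\delta_\fp(y)^{1-c}dy$, which equals $(1-q^{-1})\tau_{W,\fp}(W(K_\fp))$ by \eqref{tauW}.
\end{proof}

\subsection{Primitive vectors}

\begin{prop}\label{affine}
Let $\Phi(y,s)$ be a smooth function of compact support on $K_\Sigma^n\times\RR_{>0}$. Assume that $f(y_v)\ne0$ for all $v\in\Sigma$ on its support. Let $a\in K_\Sigma^\times$ and $P=|a|_\Sigma$. Then, as $P\to\infty$,
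\[
\frac1{P^{2c}}\sum_{\substack{x\in R^n\ \mathrm{primitive}\\ f(x)\ne0}}\Phi\Big(a^{-1}x,\frac{\Nm\fd(x)}P\Big)\longrightarrow\frac{\rho_\Sigma\fS}{\Delta^n}\int\Phi(y,s)\,s^{-c}\,ds\,dy .
\]
\end{prop}

\begin{proof}
We split the sum according to $\fd=\fd(x)$. We detect this condition and primitivity by M\"obius inversion. The sum becomes
\[
\sum_{\fd,\fe}\ \sum_{\fk\text{ prime to }\fd\fe}\mu(\fe)\mu(\fk)\,S(\fd,\fe,\fk),\qquad
S(\fd,\fe,\fk)=\sum_{\substack{x\in\fk R^n\\ x\bmod\fd\fe\,\in\, C(\fd\fe)}}\Phi\Big(a^{-1}x,\frac{\Nm\fd}P\Big).
\]
Only ideals with $\Nm\fd\asymp P$ contribute. Put $Q=P^{1/(8c)}$.

\smallskip
\emph{Step 1. The terms with $\max(\Nm\fe,\Nm\fk)>Q$.}
Let $x$ occur in such a term. Let $\fg$ be the ideal generated by its coordinates, and let $[x]\in\PP(K)$ be the point it spans. Then $\fk\mid\fg$, and $\fg$ is prime to $\fd\fe$. The coordinates of $f(x)$ generate $\fg^3\fd([x])$, so $\fd\fe\mid\fd([x])$. Thus
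\[
H([x])\ll\frac P{\Nm\fg},\qquad H(L_{[x]})\ll\frac{P^3}{\Nm\fg^3\,\Nm\fd\,\Nm\fe}\ll\frac{P^2}Q .
\]
Given $\fg$ and $[x]$, there are $O(1)$ choices for $x$, since $\|x\|_v\asymp|a|_v$ for all $v\in\Sigma$. Given $x$, there are $O(P^\eps)$ triples $(\fd,\fe,\fk)$, since they divide an ideal of norm $O(P^3)$. By Proposition \ref{upper}, these terms contribute
\[
\ll P^\eps\sum_\fg\Big(\frac P{\Nm\fg}\Big)^2\Big(\frac{P^2}Q\Big)^{c-1}\ll\frac{P^{2c+\eps}}Q .
\]

\smallskip
\emph{Step 2. Nonzero frequencies.}
Now let $\Nm\fe,\Nm\fk\le Q$. Write $\fm=\fd\fe=(m)$, $\fk=(k)$ and $J=\Nm(\fm\fk)/P$, so that $1\ll J\ll Q^2$. Multiplication by $k$ permutes $C(\fm)$. Hence the vectors in $S(\fd,\fe,\fk)$ are the $k(b+mx')$, with $x'\in R^n$ and $b$ running over representatives of $C(\fm)$. Let $\hat\Phi$ be the Fourier transform of $\Phi$ in the first variable. Poisson summation gives
\begin{equation}\label{poisson}
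S(\fd,\fe,\fk)=\frac1{(\Delta J)^n}\sum_{u\in R^n}G(m,u)\,\hat\Phi\Big(\frac{au}{mk},\frac{\Nm\fd}P\Big).
\end{equation}
Put $u'=au/(mk)$, so that $\|u\|_\Sigma=J\|u'\|_\Sigma$. Uniformly in $s$, the function $\hat\Phi(\cdot,s)$ has compact support at the finite places and decays rapidly at the infinite ones. By (F2), a translate of the unit box in $K_\Sigma^n$ contains $O(J^n)$ of the points $u'$. Therefore
\[
\sum_{u\in R^n}\|u'\|_\Sigma\,|\hat\Phi(u',s)|\ll J^n.
\]
By Lemma \ref{expsum}, the terms with $u\ne0$ contribute $O(J\,\Nm\fm^{\,n-c+\eps}/\Nm\fm_1)$ to \eqref{poisson}.

There are $O(Q)$ ideals $\fk$. We have $\Nm\fm\ll PQ$, and each $\fm$ arises from $O(P^\eps)$ pairs $(\fd,\fe)$. The ideal $\fm/\fm_1$ is squarefull, so
\[
\sum_{\Nm\fm\ll PQ}\frac1{\Nm\fm_1}\ll(PQ)^{1/2+\eps}.
\]
Since $n-c=2c-1$, the nonzero frequencies contribute in total
\[
\ll Q^3(PQ)^{2c-1/2+\eps}=o(P^{2c}).
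\]
Indeed $Q^{2c+5/2}=P^{1/4+5/(16c)}\le P^{13/32}$.

\smallskip
\emph{Step 3. The zero frequency.}
The terms with $u=0$ add up to
\[
\frac{P^n}{\Delta^n}\sum_\fd\hat\Phi\Big(0,\frac{\Nm\fd}P\Big)\sum_{\substack{\Nm\fe,\,\Nm\fk\le Q\\ \fk\text{ prime to }\fd\fe}}\frac{\mu(\fe)\mu(\fk)\,\nu(\fd\fe)}{\Nm(\fd\fe\fk)^n}.
\]
By \eqref{nusum}, dropping the bounds on $\Nm\fe$ and $\Nm\fk$ changes the inner sum by $O(P^{-c+\eps}/Q)$. As $n+1-c=2c$, it changes the total by $O(P^{2c+\eps}/Q)$. The complete inner sum is an Euler product, and it equals $w(\fd)$ by \eqref{nu} and \eqref{wp}. Lemma \ref{mean} and partial summation give
\[
\sum_\fd w(\fd)\,\hat\Phi\Big(0,\frac{\Nm\fd}P\Big)=P^{1-c}\Big(\rho_\Sigma\fS\int_0^\infty\hat\Phi(0,s)s^{-c}ds+o(1)\Big).
\]
Since $\hat\Phi(0,s)=\int\Phi(y,s)dy$, this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{blow}}
Both sides of the formula are integrals of $F$ against positive measures. By Proposition \ref{upper}, the measures on the left are bounded on compact sets, uniformly in $T$. So we may approximate $F$ uniformly and assume that it depends only on the places in $\Sigma$, after enlarging $\Sigma$.

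When $(p,t)$ lies in a compact set, all the points counted are $\lambda$-short for a fixed $\lambda$. By Lemma \ref{short}, those with $\delta_v(x)\le\eta_0$ have total mass $O(\eta_0)$, for each $v\in\Sigma$. On the other side, $\tau_{W,v}(E(K_v))=0$. Hence we may also assume that $F$ is smooth and compactly supported in
\[
\prod_{v\in\Sigma}(\PP\setminus Z)(K_v)\times\RR_{>0}^2 .
\]

By the unit theorem there is a smooth function $\chi\ge0$ on $\prod_{v\in\Sigma}(K_v^n\setminus\{0\})$ with two properties. First, $\sum_{\epsilon\in R^\times}\chi(\epsilon y)=1$ for all $y$. Second, the map $y\mapsto\|y\|_\Sigma\in\RR_{>0}$ is proper on the support of $\chi$. Then
\[
\Phi(y,s)=\chi(y)\,F\big([y],\|y\|_\Sigma,\|f(y)\|_\Sigma/s\big),
\]
extended by zero, satisfies the hypotheses of Proposition \ref{affine}. Take $P=T^{1/2}$. By \eqref{heights}, the sum in that proposition is exactly the sum in the theorem.

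It remains to compute the integral of $\Phi$. Substitute $s=\|f(y)\|_\Sigma/t$. Then
\[
s^{-c}\,ds=\|y\|_\Sigma^{3-3c}\,\delta_\Sigma(y)^{1-c}\,t^{c-1}\frac{dt}t .
\]
Write $y=\lambda\,(1,x_2,\dots,x_n)$ with $\lambda\in K_\Sigma^\times$. Then
\[
dy=\|y\|_\Sigma^n\,\frac{d\lambda}{|\lambda|_\Sigma}\prod_{v\in\Sigma}d\tau_{\PP,v}(x).
\]
The factor $\chi$ reduces the integral over $\lambda$ to one over $K_\Sigma^\times/R^\times$. Using (F3), \eqref{tauW} and $n+3-3c=2$, we find that the limit is
\[
\frac{\rho_\Sigma^2\,\fS}{\Delta^{n-1}}\int F(x,p,t)\,p^2t^{c-1}\prod_{v\in\Sigma}d\tau_{W,v}(x)\,\frac{dp}p\frac{dt}t .
\]
The variety $W$ has dimension $n-1$ and Picard group $\ZZ h\oplus\ZZ g$. By \eqref{tam}, this is the right side of the theorem.\qed

\section{Manin's conjecture for varieties of reductions}\label{smain}

In this section we prove the main theorem. For $z\in Z(K)$ we have $\Lambda_z\cong\PP^{c-1}$ and $\omega_X^{-1}|_{\Lambda_z}\cong\cO(c)\cong\omega_{\Lambda_z}^{-1}$. So an adelic metric on $\omega_X^{-1}$ also defines a Tamagawa measure $\tau_z$ on $\Lambda_z(\Ad)$.

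\begin{theo}\label{main}
Let $X$ be a variety of reductions over $K$. Let $\cH$, $\tau$ and $\tau_z$ be attached to an arbitrary adelic metric on $\omega_X^{-1}$, and let $\phi$ be a continuous function on $X(\Ad)$.
\begin{enumerate}
\item For every thin set $\Theta\supset\Theta_0$,
\[
\lim_{B\to\infty}\frac1B\sum_{\substack{L\in X(K)\setminus\Theta\\ \cH(L)\le B}}\phi(L)=\frac1c\int_{X(\Ad)}\phi\,d\tau .
\]
\item For every nonempty open subset $U\subset X$,
\[
\lim_{B\to\infty}\frac1B\sum_{\substack{L\in\Theta_0\cap U(K)\\ \cH(L)\le B}}\phi(L)=\frac1c\sum_{\substack{z\in Z(K)\\ \Lambda_z\cap U\ne\emptyset}}\int_{\Lambda_z(\Ad)}\phi\,d\tau_z ,
\]
and the series converges absolutely.
\end{enumerate}
\end{theo}

We work first with the standard metric and a continuous function $\varphi$ of compact support on $X(\Ad)\times\RR_{>0}$. For $\Omega\subset X(K)$, Proposition \ref{weight} gives
\begin{equation}\label{split}
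\sum_{L\in\Omega}\varphi\big(L,H(L)/T\big)=S_1(\Omega)+S_2(\Omega),
\end{equation}
where
\begin{align*}
S_1(\Omega)&=\sum_{\substack{x\in(\PP\setminus Z)(K)\\ L_x\in\Omega}}\varphi\Big(L_x,\frac{H(L_x)}T\Big)\psi\Big(\frac{H(x)^2}{H(L_x)}\Big),\\
S_2(\Omega)&=\sum_{z\in Z(K)}\ \sum_{L\in\Lambda_z(K)\cap\Omega}\varphi\Big(L,\frac{H(L)}T\Big)\psi\Big(\frac{H(z)^2}{H(L)}\Big).
\end{align*}

\begin{lemm}\label{S1}
As $T\to\infty$ we have
\[
T^{-c}S_1(X(K))\longrightarrow\int\varphi(L,t)\,t^c\,d\tau_X(L)\frac{dt}t .
\]
If $\Theta$ is thin, then $S_1(\Theta)=o(T^c)$.
\end{lemm}

\begin{proof}
The sum $S_1(X(K))$ is the sum of Theorem \ref{blow} for
\[
F(x,p,t)=\varphi(\pi(x),t)\,\psi(p^2/t).
\]
This function does not have compact support in $p$. However, by Proposition \ref{upper} and the decay of $\psi$, the points with $H(x)\asymp pT^{1/2}$ contribute $O(p^2(1+p)^{-4}T^c)$ in absolute value. This is summable over dyadic $p$. So Theorem \ref{blow} holds for $F$, and also for $|F|$ times any continuous function on $X(\Ad)$. Since $\int_0^\infty\psi(p^2/t)p\,dp=t/\sigma$, the first claim follows from Lemma \ref{push}.

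Next we recall why the closure of a thin set $\Theta$ in $X(\Ad)$ has measure zero (cf. \cite[\S3]{BL19}). We may assume that $\Theta$ is the image of a single proper subvariety or a single cover of degree at least two. By \cite[Theorem 3.6.2]{Ser}, there are $\kappa<1$ and infinitely many primes modulo which $\Theta$ occupies a proportion at most $\kappa$ of the points of $X$. At almost all primes, $\tau_{X,\fp}$ gives the same mass to each residue class. This proves the assertion.

So there are continuous functions $\theta\ge0$ on $X(\Ad)$, equal to $1$ on $\Theta$, with arbitrarily small integral. Applying Theorem \ref{blow} to $|F|\cdot(\theta\circ\pi)$, we get
\[
\limsup_{T\to\infty}T^{-c}|S_1(\Theta)|\ll\int\theta\,d\tau_X.
\]
The second claim follows.
\end{proof}

\begin{lemm}\label{S2}
For the standard metric, $\sum_{z\in Z(K)}\tau_z(\Lambda_z(\Ad))<\infty$. For every nonempty open $U\subset X$,
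\[
T^{-c}S_2(U(K))\longrightarrow\sum_{\Lambda_z\cap U\ne\emptyset}\int\varphi(L,t)\,t^c\,d\tau_z(L)\frac{dt}t .
\]
\end{lemm}

\begin{proof}
By Lemma \ref{geom} (3) and Lemma \ref{gon} (2), the number of $L\in\Lambda_z(K)$ with $H(L)\ll T$ is
\begin{equation}\label{dom}
\ll\frac{(T+H(z)^2)^c}{H(M_z)},
\end{equation}
uniformly in $z$. When $H(L)\asymp T$, the weight is $O((1+H(z)^2/T)^{-c})$. So the inner sum in $S_2$ is $O(T^c/H(M_z))$. This bound is summable over $z$, and we may pass to the limit term by term.

For fixed $z$, the weight tends to $\psi(0)=1$, uniformly for $H(L)\asymp T$. Manin's conjecture and equidistribution hold for the projective space $\Lambda_z$ \cite[\S6]{Pey95}. In particular its proper closed subsets are negligible. This gives the limit of each term. Letting $T\to\infty$ in \eqref{dom} also shows that $\tau_z(\Lambda_z(\Ad))\ll1/H(M_z)$, which gives the first claim.
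\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Theta\supset\Theta_0$, then $S_2(X(K)\setminus\Theta)=0$. By \eqref{split} and Lemma \ref{S1},
\begin{equation}\label{lim1}
T^{-c}\sum_{L\in X(K)\setminus\Theta}\varphi\big(L,H(L)/T\big)\longrightarrow\int\varphi\,t^c\,d\tau_X\frac{dt}t .
\end{equation}
The set $\Theta_0\cap U(K)$ is thin, and $S_2(\Theta_0\cap U(K))=S_2(U(K))$. By Lemmas \ref{S1} and \ref{S2}, the analogue of \eqref{lim1} holds for this set, with $\tau_X$ replaced by the finite measure $\sum_{\Lambda_z\cap U\ne\emptyset}\tau_z$.

Now take an arbitrary adelic metric. Then $\cH(L)=r(L)H(L)^c$ for a positive continuous function $r$ on $X(\Ad)$, and each Tamagawa measure is $r^{-1}$ times the standard one. Put $B=T^c$. We apply the two limit formulas to $\phi(L)$ times the indicator function of $\{r(L)t^c\le1\}$. This is legitimate for two reasons: the set $\{r(L)t^c=1\}$ is null for the limit measures, and the range $t\le\eps$ contributes $O(\eps^cT^c)$ by Proposition \ref{upper}. Finally,
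\[
\int_{r(L)t^c\le1}t^c\,\frac{dt}t=\frac1{c\,r(L)},
\]
which gives both statements.
\end{proof}

\section{Fano 3-fold $V_5$}\label{sV5}

In this section $X$ is a quintic del Pezzo threefold over $K$. This means a smooth Fano threefold of geometric Picard rank one and index two with $(-K_X)^3=40$. A \emph{line} on $X$ is a curve of anticanonical degree $2$.

\begin{lemm}\label{forms}
The threefold $X$ is isomorphic to a variety of reductions over $K$ with $c=2$ and $Z\cong\PP^2_K$. The lines on $X$ defined over $K$ are the $\Lambda_z$ with $z\in Z(K)$.
\end{lemm}

\begin{proof}
Let $X_0\subset Gr(2,V_0)$ be the variety of reductions defined by the symmetric $3\times3$ matrices over $K$, with $Z_0\cong\PP(K^3)$. Over $\bar K$ it is the unique quintic del Pezzo threefold (\cite{IM}, \cite[\S3.3]{IP}), and its automorphism group is $SO_3\cong PGL_2$ \cite[\S5.1]{KPS}. So $X$ is the twist of $X_0$ by a cocycle with values in $SO_3(\bar K)$. This group acts linearly on $V_0$ and on $K^3$. By Hilbert's Theorem 90, the twists of $V_0$ and $Z_0$ are $K^5$ and $\PP^2_K$. This proves the first claim.

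Each $\Lambda_z$ is a line by Lemma \ref{geom} (2). Conversely, a line in $Gr(2,V)$ is a pencil of planes through a unique point $z\in\PP$, which is rational if the line is. If the line lies in $X$, then $\beta^{-1}(z)$ has positive dimension. Hence $z\in Z$ and the line is $\Lambda_z$.
\end{proof}

\begin{theo}\label{V5}
Let $\Theta_0$ be the set of rational points of $X$ on lines defined over $K$. It is thin and Zariski dense, and Theorem \ref{main} holds for $X$ with $c=2$. For every adelic metric and every nonempty open $U\subset X$,
\[
\lim_{B\to\infty}\frac{\#\{x\in U(K)\mid\cH(x)\le B\}}B=\frac12\tau(X(\Ad))+\frac12\sum_{\ell\cap U\ne\emptyset}\tau_\ell(\ell(\Ad))>\frac12\tau(X(\Ad)),
\]
where $\ell$ runs over the lines defined over $K$.
\end{theo}

\begin{proof}
By Lemma \ref{forms}, the set $\Theta_0$ is the one defined in \S\ref{sgeo}. So it is thin and Theorem \ref{main} applies. The divisor $E$ is a $\PP^1$-bundle over $\PP^2_K$ which dominates $X$. Hence $\Theta_0=\pi(E(K))$ is Zariski dense, and some line defined over $K$ meets $U$.

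The set $\Theta=\Theta_0\cup(X\setminus U)(K)$ is thin, and $U(K)$ is the disjoint union of $X(K)\setminus\Theta$ and $\Theta_0\cap U(K)$. Adding the two formulas of Theorem \ref{main} with $\phi=1$, we obtain the limit. The inequality holds because every $\tau_\ell(\ell(\Ad))$ is positive.
\end{proof}

\end{document}
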